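\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\IRB}{\mathsf{IRB}}
\newcommand{\upIRB}{\mathsf{IRB}_{\nearrow}}
\newcommand{\downIRB}{\mathsf{IRB}_{\nwarrow}}
\newcommand{\ALT}{\mathsf{Alt}}
\newcommand{\ALTT}{\mathsf{Alt}^{(2)}}
\newcommand{\Funnel}{\mathsf{Funnel}}
\newcommand{\busy}{\mathrm{busy}}
\newcommand{\turns}{\mathrm{turns}}
\newcommand{\runs}{\mathrm{runs}}
\newcommand{\lca}{\mathrm{lca}}
\newcommand{\rev}[1]{\overline{#1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Ctop}{C^{\uparrow}}

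\title{A second-order Wilber bound and an\\ $O(\lg\lg\lg n)$-competitive binary search tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Each of Wilber's two lower bounds can underestimate the optimal binary search tree (BST) cost of a sequence $X\in[n]^m$ by a factor $\Theta(\lg\lg n)$. The matching competitive ratio $O(\lg\lg n)$ of Tango trees has been the best known since 2004. We introduce a \emph{second-order} version of Wilber's Alternation bound, show that the Independent Rectangle bound dominates it, and give a deterministic online BST whose cost exceeds it by a factor of only $O(\lg\lg\lg n)$. This BST is therefore $O(\lg\lg\lg n)$-competitive, and the Independent Rectangle bound determines the optimal cost up to the same factor. We also show that the factor is tight for the new bound, however its reference tree and decomposition are chosen.
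\end{abstract}

\section{Introduction}

Let $\OPT(X)$ be the least cost at which a binary search tree that knows the sequence $X=(x_1,\ldots,x_m)\in[n]^m$ in advance can serve it. Sleator and Tarjan's \emph{dynamic optimality conjecture}~\cite{ST85} predicts that an online BST can come within a constant factor of $\OPT(X)$ on every $X$. Tango trees~\cite{DHIP07} come within a factor $O(\lg\lg n)$, as do multi-splay trees~\cite{WDS06}. The two main candidates for optimality have recently caught up, or nearly so. Splay trees are $O(\lg\lg n\cdot(\lg\lg\lg n)^2)$-competitive~\cite{CHH26}, and Greedy is $O(\lg\lg n)$-competitive~\cite{Lew26}, which improves on~\cite{GPSW26}. The ratio $O(\lg\lg n)$ itself has not moved (see~\cite{Iac26} for a current account). One explanation is that the two classical lower bounds of Wilber~\cite{Wil89} are too weak to certify anything better.

\paragraph*{Wilber's bounds}
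The \emph{Alternation bound} $\ALT_\cT(X)$ sends the accesses down a fixed reference tree $\cT$ and counts how often each node switches between its children. The \emph{Funnel bound} $\Funnel(X)$ needs no reference tree. Lecomte and Weinstein~\cite{LW20} proved that $\ALT_\cT(X)\le O(\Funnel(X)+m)$ for sequences without repeats. They also found sequences on which the Funnel bound is larger by a factor $\Omega(\lg\lg n)$ for all $\cT$ at once (see also~\cite{CCS23,JLWY24}). Cao, Qi and Wang~\cite{CQW26} then showed that the Funnel bound can itself be a factor $\Omega(\lg\lg n)$ below $\OPT$.

\paragraph*{The Independent Rectangle bound}
The bound $\IRB(X)$ of Demaine et al.~\cite{DHIKP09} dominates both of Wilber's bounds, and it may still be tight. Yet, to our knowledge, the best guarantee for it was the factor $O(\lg\lg n)$ that it inherits from the Alternation bound.

\paragraph*{The second-order Alternation bound}
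Cut $\cT$ into a top part and several bottom parts, and do the same recursively inside each part, as in a van Emde Boas tree~\cite{vEB75}. Call the resulting decomposition $\cD$. The Alternation bound counts alternations between \emph{left and right}. The quantity $\ALTT_\cD(X)$, defined in Section~\ref{sec:prelims}, counts how often the switches themselves alternate between \emph{top and bottom}. We call $\ALT_\cT+\ALTT_\cD$ the second-order Alternation bound. Our first result is that it is indeed a lower bound.

\begin{theorem}[$\IRB$ dominates the second-order bound]\label{thm:domination}
For every $X\in[n]^m$, every reference tree $\cT$ on $[n]$ and every decomposition $\cD$ of $\cT$,
\[\ALT_\cT(X)+\ALTT_\cD(X)\le 17\,\IRB(X)+12m+5n.\]
\end{theorem}

Our main result is that an online BST can get exponentially closer to this bound than is possible for either of Wilber's.

\begin{theorem}[An $O(\lg\lg\lg n)$-competitive BST]\label{thm:bst}
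Let $\cT$ be the perfect tree of height $\lceil\lg n\rceil$ and let $\cD$ be its van Emde Boas decomposition. There is a deterministic online BST that, from any initial tree, serves every $X\in[n]^m$ at cost
\[O(\lg\lg\lg n)\cdot\big(\ALT_\cT(X)+\ALTT_\cD(X)+m\big)+O(n).\]
This is at most $O(\lg\lg\lg n)\cdot(\IRB(X)+m+n)\le O(\lg\lg\lg n)\cdot(\OPT(X)+n)$.
\end{theorem}

Cost is measured as in~\cite{DHIKP09}, by the number of nodes touched, or equivalently by pointer moves and rotations. The algorithm chooses its rotations in polynomial time using tables kept outside the tree, and this bookkeeping is not charged. For $m\ge n$ we thus also get a polynomial-time $O(\lg\lg\lg n)$-approximation of the offline optimum.

Finally, the factor in Theorem~\ref{thm:bst} is exactly right for the new bound.

\begin{theorem}[Tight separation]\label{thm:separation}
For infinitely many $n$ there is a sequence $\tilde X\in[n]^m$ with $m\ge n$ such that $\Funnel(\tilde X)$ and $\OPT(\tilde X)$ are $\Omega(m\lg\lg\lg n)$, while $\ALT_\cT(\tilde X)+\ALTT_\cD(\tilde X)\le O(m)$ for all $\cT$ and all $\cD$.
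\end{theorem}

We do not settle whether $\OPT(X)\le O(\IRB(X)+m+n)$. Theorem~\ref{thm:bst} limits any gap to $O(\lg\lg\lg n)$, and Theorem~\ref{thm:separation} shows that a cleverer choice of $\cT$ and $\cD$ cannot reduce this further.

\paragraph*{Techniques}
Tango trees lose a factor $\lg\lg n$ because they store paths of $\lg n$ nodes in balanced trees. We apply the idea of Tango trees a second time, to the \emph{depths} along these paths, so that our balanced trees hold only $O(\lg\lg n)$ items. This structure has to be updated at each second-order alternation, and the heart of the paper is to show that these updates are affordable. Some of them can be charged to the signed Greedy algorithm that defines $\IRB$, run on either $X$ or its reverse. Each of the remaining ones makes a change of direction of the sequence invisible at the next coarser scale, which lets us bound their number by a telescoping sum. For Theorem~\ref{thm:separation}, we show that on a path-like reference tree the second-order bound is no better than an ordinary Alternation bound, and then compose the construction of~\cite{LW20} with itself.

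\paragraph*{Remark on related work}
The closest precedent for Theorem~\ref{thm:domination} is in~\cite{CQW26}. Their sequences are built recursively so that each visit to a strip of keys starts where the previous one stopped, and they obtain one extra independent rectangle from almost every visit. Lemma~\ref{lemma:forward} finds a gain of this kind in arbitrary sequences. Comparisons between coarse and fine scales also appear in~\cite{CCS23,JLWY24,GPSW26}. Arguing on both a sequence and its reverse is an idea from~\cite{LW20}, and preferred paths maintained by splits and joins are from~\cite{DHIP07}.

\section{Preliminaries}\label{sec:prelims}

Sequences may repeat keys, $n\ge2$, and iterated logarithms are taken to be at least $1$. The reverse of $X$ is $\rev X$. To serve $x_t$, a BST picks a connected set of nodes containing the root and $x_t$, pays its size, and may rearrange it. In particular $\OPT(X)\ge m$. We draw access $t$ as the point $(x_t,t)$, in column $x_t$ and row $t$.

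\begin{definition}[Independent Rectangle bound]
Build a point set $G_\nearrow$ row by row. Let $h_t(w)$ be the last row before $t$ in which column $w$ has a point, or $0$ if there is none. Row $t$ consists of the access $(x_t,t)$ and of the \emph{added points} $(w,t)$ such that $w<x_t$ and $h_t(w)>h_t(w')$ for all $w'\in(w,x_t]$. Let $\upIRB(X)$ be the number of added points. Define $\downIRB(X)$ by exchanging left and right, and let $\IRB(X):=\upIRB(X)+\downIRB(X)$.
\end{definition}

This is the signed Greedy algorithm of~\cite{DHIKP09}. A \emph{link} of a point set is the segment between two consecutive points of a row, so $G_\nearrow$ has exactly $\upIRB(X)$ links. We will use the definition in the following form.

\begin{fact}\label{fact:greedy}
For every $a\le x_t$, the rightmost maximizer of $h_t$ on $[a,x_t]$ has a point in row $t$. If $(w,t)\in G_\nearrow$, then $w$ is the only maximizer of $h_t$ on $[w,x_t]$.
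\end{fact}

\begin{definition}[network]
A set $Y\subseteq[n]\times[m]$ is a \emph{network} for $X$ if it contains the accesses, and any two accesses $(x_s,s)$ and $(x_t,t)$ with $s<t$ and $x_s<x_t$ are joined by a path that moves only up and right and has all its corners in $Y$.
\end{definition}

The next lemma is known~\cite{Har06,DHIKP09} (see also~\cite{KS16}). We include a proof that allows repeated keys.

\begin{lemma}\label{lemma:network}
The set $G_\nearrow$ is a network, and every network has at least $\upIRB(X)$ points. Consequently, $\IRB(X)\le2\,\OPT(X)$ and $\IRB(\rev X)\le\IRB(X)+2m$.
\end{lemma}

\begin{proof}
We show by induction on $t$ that any two points $(a,s),(w,t)\in G_\nearrow$ with $a\le w$ and $s\le t$ are joined by a path. This is clear if $s=t$. Otherwise let $z$ be the rightmost maximizer of $h_t$ on $[a,x_t]$. Then $h_t(z)\ge s$, and Fact~\ref{fact:greedy} gives $z\le w$ and $(z,t)\in G_\nearrow$. Go to $(z,h_t(z))$ by induction, then up to $(z,t)$, then right.

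Now let $Y$ be any network and let $(z,t)$ be an added point. Let $H$ be the maximum of $h_t$ on $(z,x_t]$, and let $r$ be the first row after $H$ in which column $z$ has a point of $G_\nearrow$. Then $r<t$, and
\begin{equation}\label{eq:box}
(z,x_t]\times[r,t)\text{ contains no point of }G_\nearrow.
\end{equation}
The point $(z,r)$ is an access. Indeed, if it were added, then $x_r>x_t$ by~\eqref{eq:box}, so $h_r(z)>H$, contrary to the choice of $r$. Let $(z',t)$ be the next point of $G_\nearrow$ to the right of $(z,t)$. The path of $Y$ from $(z,r)$ to $(x_t,t)$ crosses the line $x=z'-\frac12$ on a link of $Y$ contained in $[z,x_t]\times[r,t]$. Assign this link to $(z,t)$.

Suppose the same link is assigned to another added point $(\hat z,\hat t)$, with row $\hat r$ in place of $r$. By symmetry, assume that $t<\hat t$, or that $t=\hat t$ and $z<\hat z$. The link lies in $[\hat z,x_{\hat t}]\times[\hat r,\hat t\,]$, so $\hat z<z'\le x_{\hat t}$ and $\hat r\le t$. If $t=\hat t$, this contradicts the choice of $z'$. If $t<\hat t$, the point $(z',t)$ violates~\eqref{eq:box} for $(\hat z,\hat t)$. Hence $Y$ has at least $\upIRB(X)$ links, and at least as many points.

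Draw each key $w$ that a BST touches at time $t$ as the point $(w,t)$. Any two of these points in different rows and columns span a rectangle containing a third~\cite{DHIKP09}. By induction on the size of the rectangle, the points form a network, so $\upIRB(X)\le\OPT(X)$. Finally, reversing time turns the point set that defines $\downIRB(X)$ into a network for $\rev X$, so $\upIRB(\rev X)\le\downIRB(X)+m$. Adding the mirror images of these two inequalities completes the proof.
\end{proof}

A \emph{reference tree} on $[n]$ is a binary tree with leaves $1,\ldots,n$, in this order, in which every internal node has two children. We consider a node to be below itself.

\begin{definition}[Alternation bound]
An internal node $u$ \emph{switches} at time $t$ if $x_t$ is below $u$, and the previous access below $u$ either does not exist or went to the other child of $u$. Let $\ALT_\cT(X)$ be the total number of switches.
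\end{definition}

\begin{definition}[clusters and decompositions]
A \emph{cluster} is a nonempty connected set of internal nodes of $\cT$. Its \emph{root} is its highest node. Its \emph{exits} are the nodes outside it whose parent is inside it, ordered from left to right.

A \emph{decomposition} $\cD$ is a family of clusters obtained as follows. Start from the cluster of all internal nodes. Recursively divide each cluster $C$ with $|C|\ge2$ into a \emph{top part} $\Ctop$, which is a smaller cluster with the same root, and \emph{bottom parts}, which are the components of $C\setminus\Ctop$. The bottom part rooted at an exit $y$ of $\Ctop$ is denoted $C_y$.
\end{definition}

The clusters of $\cD$ form a tree whose leaves are the singletons. Counting branching nodes in this tree gives the following.

\begin{fact}\label{fact:branch}
For any set $U$ of internal nodes, at most $|U|$ clusters of $\cD$ have two different parts that meet $U$. In particular, fewer than $n$ clusters are not singletons.
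\end{fact}

\begin{definition}[trace]
For each access below the root of a cluster $C$, write down the exit of $C$ it passes through, and merge each maximal run of equal exits into one \emph{entry}. The resulting list is the \emph{trace} of $C$. Two consecutive entries form a \emph{step}, which goes either left or right. We say that $C$ \emph{changes} at time $t$ if an entry starts at time $t$.
\end{definition}

Note that $C$ changes at time $t$ if and only if one of its nodes switches at time $t$.

\begin{definition}[second-order alternations]
Let $C\in\cD$ with $|C|\ge2$, and let $y$ be an exit of $\Ctop$. A \emph{visit to $y$} is a maximal run of consecutive entries of the trace of $C$ that are below $y$. It is \emph{busy} if it has at least two entries. Let $\busy(C)$ be the number of busy visits, over all $y$, and let
\[\ALTT_\cD(X):=\sum_{C\in\cD,\ |C|\ge2}\busy(C).\]
\end{definition}

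For example, let $\cT$ be the perfect tree on four leaves, with its root as the top part. The sequence $(1,2,3,2,1,4,3)$ has visits $[1,2]$, $[3]$, $[2,1]$ and $[4,3]$, three of which are busy.

To explain the name, call a change of $C$ \emph{upper} if $\Ctop$ changes at the same time, and \emph{lower} otherwise. Visits start exactly at upper changes, so $\busy(C)$ is the number of maximal runs of lower changes.

\section{The Independent Rectangle bound dominates the second-order Alternation bound}

We first recall the known argument for the first-order term.

\begin{lemma}\label{lemma:first-order}
$\ALT_\cT(X)\le\IRB(X)+n$.
\end{lemma}

\begin{proof}
Suppose $u$ switches from left to right at time $t$, and the previous access below $u$ was at time $s$. The path of $G_\nearrow$ between these two accesses uses a link, in a row of $[s,t]$, whose two columns have lowest common ancestor $u$. For fixed $u$ the intervals $[s,t]$ are disjoint, so there are at most $\upIRB(X)$ such switches in total. Likewise, at most $\downIRB(X)$ switches go from right to left. The remaining switches are first accesses, at most one per node.
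\end{proof}

\subsection{Four kinds of busy visits}

Fix a cluster $C$. If $V$ and $V'$ are successive busy visits to the same $y$, the \emph{pause} before $V'$ is the part of the trace of $C$ from the last entry of $V$ to the first entry of $V'$, both included. Visits are maximal, so the pause has at least one entry that is not below $y$. Each such entry is to the left or to the right of $y$.

\begin{definition}[kinds of busy visits]
A busy visit $V'$ to $y$ is \emph{fresh} if it is the first busy visit to $y$, or if the entries below $y$ in the pause before it are not all equal. Otherwise, let $d$ be the direction of the last step of the previous busy visit $V$ to $y$, and let $d'$ be the direction of the first step of $V'$. Then $V'$ is
\begin{itemize}
\item \emph{forward} if the pause has an entry on side $d'$ of $y$;
\item \emph{backward} if the pause has an entry on the side of $y$ opposite to $d$;
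\item \emph{smooth} if it is neither forward nor backward.
\end{itemize}
\end{definition}

We bound each kind separately. All counts are totals over the clusters of $\cD$.

\begin{lemma}\label{lemma:fresh}
There are at most $\ALT_\cT(X)$ fresh visits.
\end{lemma}

\begin{lemma}\label{lemma:forward}
There are at most $2\,\IRB(X)$ forward visits and at most $2\,\IRB(\rev X)$ backward visits.
\end{lemma}

\begin{lemma}\label{lemma:smooth}
If $R$ busy visits are not smooth, then $\ALTT_\cD(X)\le3R+\ALT_\cT(X)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemma:fresh}]
We charge a fresh visit to $y$ to a time at which both $\Ctop$ and $C_y$ change. For the first busy visit to $y$, take the time of the first access below $y$. For any other fresh visit, the pause contains two successive entries below $y$ that differ. They belong to different visits, because the pause contains at most one entry of each visit to $y$. Take the time at which the later one starts.

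Different fresh visits of $C$ are charged to different times. By Fact~\ref{fact:branch}, the number of clusters that charge time $t$ is at most the number of nodes that switch at time $t$.
\end{proof}

\subsection{Charging forward visits to links}

Suppose the sequence goes to the left of $y$, comes back to the exit where it had stopped, and then steps left while staying below $y$. This step enters columns that have received no point since before the excursion, so signed Greedy must connect them to it by a link. The only complication is that a move at a finer scale may create this link early.

\begin{proof}[Proof of Lemma~\ref{lemma:forward}]
Reversing $X$ reverses all traces. If $V'$ is backward for $X$, then the reverse of the previous busy visit $V$ is forward for $\rev X$. So it is enough to count forward visits. By left-right symmetry, it is enough to show that at most $2\,\upIRB(X)$ of them start with a step to the left.

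Let $V'$ be such a visit to $y$ in cluster $C$. Let $z$ be the exit in its first entry, and let $t$ be the time at which its second entry starts. Let $K$ be the interval of keys that are below $y$ and to the left of $z$, so that $x_t\in K$. Choose an access of the pause to the left of $y$, at time $t_1$, and let $t_0$ be the time of the last access below $y$ before $t_1$. Since $V'$ is not fresh,
\begin{equation}\label{eq:still}
\text{every access below $y$ during $[t_0,t)$ is below $z$.}
\end{equation}
Let $s$ be the first row after $t_0$ in which $G_\nearrow$ has a point in a column of $K$, and let $q$ be the leftmost such column in that row. We have $s\le t$.

\begin{claim}\label{claim:link}
The key $x_s$ is below $y$, and row $s$ has a link from some column $p$ to $q$, with $p<q$ and $\lca(p,q)\in\Ctop$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:link}]
By the choice of $s$ we have $h_s\le t_0$ on $K$, whereas $h_s(x_{t_0})\ge t_0$. Since $q<x_{t_0}$ and $q$ is the only maximizer of $h_s$ on $[q,x_s]$, it follows that $q\le x_s<x_{t_0}$. So $x_s$ is below $y$, and the choice of $t_0$ gives $s>t_1$.

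Now $h_s\le t_0$ on $K$ and on $[q,x_s]$, hence on $[\min K,x_s]$. But $h_s(x_{t_1})\ge t_1>t_0$. By Fact~\ref{fact:greedy}, row $s$ has a point in a column of $[x_{t_1},\min K)$. Let $p$ be the rightmost such column, so that $p$ and $q$ are joined by a link. Both are below the root of $C$, and only $q$ is below $y$. Thus $\lca(p,q)\in\Ctop$.
\end{proof}

Charge $V'$ to this link. In each of the following two cases, the link determines $V'$.
\begin{itemize}
\item If $s=t$, then $C$ changes at time $s$ and $\Ctop$ does not. So $C$ is the smallest cluster that contains $\lca(p,q)$ and changes at time $s$, and $V'$ is the visit of $C$ that contains access $s$.
\item If $s<t$, then $x_s$ is below $z$ by~\eqref{eq:still}, while $q$ is below $y$ but not below $z$. Hence $\lca(q,x_s)\in C_y$. So $C$ is the smallest cluster that contains both $\lca(p,q)$ and $\lca(q,x_s)$. Then $y$ is the exit of $\Ctop$ above $q$, and $V'$ is the first busy visit to $y$ whose second entry starts after time $s$.
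\end{itemize}
Therefore each of the $\upIRB(X)$ links is charged at most twice.
\end{proof}

\subsection{Paying for smooth visits with turns}

The typical smooth visit occurs in a scan that goes back and forth, such as $1,2,3,4,3,2,1$. Restricted to the keys $\{1,2\}$, the sequence turns around at $2$. In the whole sequence this turn has vanished. Turns can only vanish as often as they are created, and we will see that they are created only by switches and by visits we have already paid for.

\begin{proof}[Proof of Lemma~\ref{lemma:smooth}]
A \emph{turn} of a trace is an entry whose incoming and outgoing steps both exist and have opposite directions. Let $\turns(C)$ be the number of turns in the trace of $C$. Fix $C$ with $|C|\ge2$, and suppose that it has $S_C$ smooth visits and $R_C$ other busy visits.

Consider the pause before a smooth visit to $y$. Its entries that are not below $y$ are all on side $d$, and none is on side $d'$. There is at least one such entry, so $d'$ is opposite to $d$. This has two consequences.
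\begin{enumerate}
\item[(a)] Neither end of the pause is a turn in the trace of $C$. The first is entered and left in direction $d$, and the last in direction $d'$.
\item[(b)] In the trace of $C_y$, the pause collapses to a single entry, and this entry is a turn.
\end{enumerate}

Now sort the turns of $C$ by their position in their visit.
\begin{itemize}
\item A turn that is a whole visit is also a turn of $\Ctop$, whose entries correspond to the visits. There are at most $\turns(\Ctop)$ of these.
\item A turn in the interior of a busy visit to $y$ has the same two neighbors in the trace of $C_y$. So it is a turn of $C_y$, and not one of those in~(b). Different pauses give different turns in~(b), so there are at most $\sum_y\turns(C_y)-S_C$ of these.
\item Any other turn is the first or last entry of a busy visit. There are $2(S_C+R_C)$ such entries, and~(a) rules out $2S_C$ of them.
\end{itemize}
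Hence $\turns(C)\le\turns(\Ctop)+\sum_y\turns(C_y)-S_C+2R_C$, which gives
\[\busy(C)=S_C+R_C\le3R_C+\turns(\Ctop)+\sum_y\turns(C_y)-\turns(C).\]
Sum over $C$. Every cluster except the largest is a part of exactly one cluster, so the turns telescope to at most $\sum_u\turns(\{u\})$. The trace of $\{u\}$ has one entry per switch of $u$, so this is at most $\ALT_\cT(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:domination}]
Lemmas~\ref{lemma:network}, \ref{lemma:fresh} and~\ref{lemma:forward} give $R\le\ALT_\cT(X)+4\,\IRB(X)+4m$. By Lemma~\ref{lemma:smooth},
\[\ALT_\cT(X)+\ALTT_\cD(X)\le5\,\ALT_\cT(X)+12\,\IRB(X)+12m,\]
and Lemma~\ref{lemma:first-order} finishes the proof.
\end{proof}

\section{An $O(\lg\lg\lg n)$-competitive BST}\label{sec:bst}

Let $L:=\lceil\lg n\rceil$ and $N:=2^L<2n$. In this section $\cT$ is the perfect tree on $[N]$, and $\cD$ is its \emph{van Emde Boas decomposition}: the top part of a cluster with $k\ge2$ levels consists of its first $\lceil k/2\rceil$ levels. The depth ranges of the clusters form a binary tree of intervals, of height $\lceil\lg L\rceil$, on $\{0,\ldots,L-1\}$. We call them the \emph{standard ranges}.

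We describe our BST through a family of key intervals that it keeps as subtrees. A family of sets is \emph{laminar} if any two members are nested or disjoint.

\begin{definition}[skeleton]
A \emph{skeleton} is a laminar family of nonempty intervals of $[N]$ that contains $[N]$ and all singletons. The \emph{children} of a member are the maximal members strictly inside it. The \emph{degree} of the skeleton is the largest number of children of a member.
\end{definition}

Theorem~\ref{thm:bst} will follow from the next two lemmas.

\begin{lemma}\label{lemma:skeleton}
One can compute online skeletons $\cF_0,\ldots,\cF_m$ of degree $O(\lg\lg n)$ such that $\{x_t\}$ is a child of $[N]$ in $\cF_t$, and
\[\sum_{t=1}^m|\cF_t\mathbin{\triangle}\cF_{t-1}|\le O\big(\ALT_\cT(X)+\ALTT_\cD(X)\big).\]
\end{lemma}

\begin{lemma}\label{lemma:simulate}
Suppose that skeletons $\cF_0,\ldots,\cF_m$ of degree at most $\Delta$ are given online, and that $\{x_t\}$ is a child of $[N]$ in $\cF_t$. Then an online BST can serve $X$, from any initial tree, at cost
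\[O(\lg\Delta)\cdot\Big(m+\sum_{t=1}^m|\cF_t\mathbin{\triangle}\cF_{t-1}|\Big)+O(n).\]
\end{lemma}

\subsection{A skeleton that rarely changes}

\begin{definition}[segments and their intervals]\label{def:segments}
Suppose that each internal node of a reference tree has one \emph{preferred} child. A \emph{segment} is a downward path of internal nodes that follows preferred children, and a \emph{preferred path} is a maximal segment. For a segment $\sigma$, let $\lambda(\sigma)$ be the set of keys below the non-preferred left children of its nodes. Define $\rho(\sigma)$ likewise with right children.
\end{definition}

Both $\lambda(\sigma)$ and $\rho(\sigma)$ are intervals, possibly empty. The intervals of a laminar family of segments are again laminar. This is clear on a single preferred path. For two different preferred paths, either their top nodes are incomparable, or one path lies entirely below a non-preferred child of a node of the other.

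As in Tango trees, each node prefers the child taken by the last access below it (initially the left one). We also give each node a \emph{stamp}, which is the last time it switched (initially $0$).

\begin{definition}[pieces and pivots]
A \emph{piece} is a segment whose depths form a standard range. Its \emph{pivot} is its node with the largest stamp, with ties going to the highest node. For an internal node $u$, let $\eta(u)$ be the longest piece with pivot $u$. Let $\eta^\uparrow(u)$ and $\eta^\downarrow(u)$ be the parts of $\eta(u)$ strictly above and strictly below $u$.
\end{definition}

Every piece runs from the root of a cluster to the last level of that cluster. The pieces containing $u$ form a chain starting at $\{u\}$, in which each is the top or bottom \emph{half} of the next. If $u$ is the pivot of one of them, it is the pivot of all the shorter ones.

\begin{proof}[Proof of Lemma~\ref{lemma:skeleton}]
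Using the preferences and stamps after access $t$, let $\cF_t$ consist of the following sets, whenever they are nonempty:
\begin{itemize}
\item all singletons;
\item for each preferred path $P$, the set of keys below its top node, as well as $\lambda(P)$ and $\rho(P)$;
\item for each internal node $u$, the sets $\lambda(\sigma)$ and $\rho(\sigma)$ for $\sigma=\eta(u),\ \eta^\uparrow(u),\ \{u\},\ \eta^\downarrow(u)$.
\end{itemize}

\emph{Degree.} The depths of a preferred path form an interval, so the path is the disjoint union of $O(\lg\lg n)$ maximal pieces. Each of them equals $\eta(v)$ for its pivot $v$. Next, $\eta(u)$ is the disjoint union of $\eta^\uparrow(u)$, $\{u\}$ and $\eta^\downarrow(u)$. Finally, follow the chain of pieces from $\eta(u)$ down to $\{u\}$. The halves that do not contain $u$ partition $\eta^\uparrow(u)$ and $\eta^\downarrow(u)$, and there are at most $\lceil\lg L\rceil$ of them. Each equals $\eta(v)$ for its own pivot $v$, because the next longer piece has pivot $u\ne v$.

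This recursion reaches every node as a pivot, so it generates all the segments listed above. They therefore form a laminar family, in which each segment with more than one node is a union of $O(\lg\lg n)$ smaller ones. The intervals $\lambda(\sigma)$ and $\rho(\sigma)$ split as $\sigma$ does. At the bottom of the recursion, $\lambda(\{u\})$ or $\rho(\{u\})$ is the set of keys below the non-preferred child of $u$, which is a leaf or the top of a preferred path $P$. The keys below the top of $P$ split into $\lambda(P)$, $\rho(P)$ and the leaf that $P$ leads to. So $\cF_t$ is a skeleton of degree $O(\lg\lg n)$. The preferred path from the root leads to $x_t$, so $\{x_t\}$ is a child of $[N]$.

\emph{Number of changes.} Let $k_t$ be the number of nodes that switch at time $t$. Say that a cluster \emph{flips} at time $t$ if it has an upper change at time $t$ and its previous change was lower, or vice versa. Let $a_t$ be the number of clusters that flip at time $t$. Then $\sum_tk_t=\ALT_\cT(X)$ and $\sum_ta_t\le2\,\ALTT_\cD(X)$. It suffices to prove that $|\cF_t\mathbin{\triangle}\cF_{t-1}|\le O(k_t+a_t)$.

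Only switching nodes alter their preference or their stamp. A preferred path and its intervals are therefore unaffected unless the path contains a switching node or starts at a child of one. This concerns at most $2k_t$ old paths and $2k_t$ new ones. The intervals listed for switching nodes $u$ account for another $O(k_t)$ changes.

Let $u$ be a node that does not switch. The new piece $\eta(u)$ contains no switching node, since such a node would have a larger stamp than $u$. So it was already a piece with pivot $u$, with the same preferences. If it equals the old $\eta(u)$, the intervals listed for $u$ are unchanged. Otherwise, it is one half of an old piece $\gamma$ whose pivot was $u$. Let $C$ be the cluster of $\gamma$. Since $C$ determines $\gamma$ and hence $u$, it remains to show that $C$ flips.

The half of $\gamma$ that does not contain $u$ has a switching node, or else $\gamma$ would still be a piece with pivot $u$. So $C$ changes at time $t$. If $u$ is in the bottom half, the change is upper. If $u$ is in the top half, then $x_t$ passes through all of that half and switches none of its nodes, so the change is lower.

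This is not the first change of $C$. If it were, all old stamps in $C$ would be $0$, so $u$ would be the root of $C$ and would switch at time $t$. Let $s$ be the time of the previous change. Then $\gamma$ is the path of $x_s$ through $C$, and its pivot $u$ is the highest node of $C$ that switched at time $s$. So the change at time $s$ was upper exactly if $u$ is in the top half. In both cases, $C$ flips.
\end{proof}

\subsection{From skeletons to rotations}

We use two standard facts. First, any two binary trees on the same $r$ ordered leaves are $O(r)$ rotations apart~\cite{CW82}. Second, a balanced (red-black) tree with at most $\Delta$ leaves can be \emph{split} at any position with $O(\lg\Delta)$ rotations, so that the two sides become balanced subtrees of the root. Conversely, two balanced sibling subtrees with at most $\Delta$ leaves in total can be \emph{joined} into one balanced tree with $O(\lg\Delta)$ rotations~\cite{DHIP07}.

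It is convenient to rotate anywhere in the tree without paying to get there. This is harmless, as in the normal forms of~\cite{Wil89,Luc88}. We spell out the online version.

\begin{lemma}\label{lemma:delay}
Suppose an online procedure performs $M$ rotations at arbitrary places in a BST, and has $x_t$ at the root when it serves access $t$. Then an online BST serves $X$ at cost at most $M+m$.
\end{lemma}

\begin{proof}
Identify a rotation with the pair of keys on the rotated edge. A rotation contracts this edge and expands it the other way, so consecutive rotations on disjoint pairs commute. Keep the rotations of the procedure in a list of pending rotations. To serve $x_t$, view the pending pairs as the edges of a graph on the keys, and let $Q$ be the component of $x_t$. Execute, in order, the pending rotations inside $Q$, and remove them from the list. This is legitimate because they commute with the other pending rotations.

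The rotations still pending do not involve $x_t$, and they would leave $x_t$ at the root. So $x_t$ is now the root. A rotation inside $Q$ affects neither whether $Q$ contains the root, nor how $Q$ is partitioned into connected components of the tree. Each executed pair was adjacent at some moment, so $Q$ is connected and contains the root throughout. The access costs $|Q|$, which is at most one more than the number of rotations executed.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:simulate}]
We maintain a binary tree with leaves $[N]$ in which each member of $\cF_t$ is the leaf set of a node, and is connected to its children by a balanced tree.

To pass from $\cF_{t-1}$ to $\cF_t$, consider the skeleton $\cG:=\cF_{t-1}\cap\cF_t$. Assign each interval of $\cF_t\mathbin{\triangle}\cF_{t-1}$ to the smallest member of $\cG$ that contains it. Suppose that $I\in\cG$ is assigned $c\ge1$ intervals. Their endpoints cut the list of children of $I$ in $\cG$ into at most $2c+1$ \emph{bundles}. Each bundle consists of consecutive siblings in $\cF_{t-1}$, and also in $\cF_t$. We proceed in three stages.
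\begin{enumerate}
\item Split the balanced trees of $I$ and of the old intervals assigned to $I$ at the boundaries between bundles. After $O(c)$ splits, every bundle has a balanced tree of its own.
\item The tree between $I$ and the bundles has at most $2c+1$ leaves. With $O(c)$ rotations, turn it into a tree in which every new interval assigned to $I$ is a node.
\item With $O(c)$ joins, from the bottom up, assemble the balanced trees of the new intervals and of $I$.
\end{enumerate}
Every split or join involves the children of a single member of $\cF_{t-1}$ or $\cF_t$, so it takes $O(\lg\Delta)$ rotations. The whole update takes $O(\lg\Delta)\cdot|\cF_t\mathbin{\triangle}\cF_{t-1}|$ rotations, and afterwards leaf $x_t$ has depth $O(\lg\Delta)$.

To obtain a BST on $[n]$, delete the leaves larger than $n$ and suppress nodes with one child. Each rotation becomes one rotation or none. Then add a new root whose left child is a leaf $0$, and store key $x$ in the internal node that separates leaves $x-1$ and $x$. Key $x_t$ is an ancestor of leaf $x_t$, so $O(\lg\Delta)$ rotations take it to the root and back. The initial tree is brought into shape with $O(n)$ rotations. Now apply Lemma~\ref{lemma:delay}.
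\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bst}]
Combine Lemmas~\ref{lemma:skeleton} and~\ref{lemma:simulate}, with $\Delta=O(\lg\lg n)$. The last two inequalities of the theorem follow from Theorem~\ref{thm:domination}, applied on $[N]$, and from Lemma~\ref{lemma:network}.
\end{proof}

\section{Separation between the second-order Alternation bound and the Funnel bound}

The construction of~\cite{LW20} uses geometrically spaced keys, on which every reference tree looks like a path on average. On a path, alternating between top and bottom amounts to alternating between intervals of keys. So the second-order bound should be no stronger there than the first-order bound of some other tree. The next lemma makes this precise.

\begin{lemma}\label{lemma:path}
Let $\cD$ be a decomposition of a reference tree $\cT$ on $[n]$. Fix a preferred child for each internal node, once and for all, and let $\ell(x)$ be the number of non-preferred edges on the path to $x$. There is a reference tree $\cT'$ on $[n]$ such that, for all $X$,
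\[\ALTT_\cD(X)\le3\,\ALT_{\cT'}(X)+2\sum_t\ell(x_t)+6n.\]
\end{lemma}

Accesses can leave a path on either side, so the proof needs the fact that the Alternation bound behaves well when two sequences are interleaved. This was shown in~\cite{BGH26}. We prove the form we need, which is~\eqref{eq:interleave} below.

\begin{proof}
Say that an access \emph{departs} at $u$ if it goes from $u$ to its non-preferred child. For a cluster $C$, let $H_C$ be the longest segment inside $C$ that starts at its root. A busy visit to $y$ uses two different exits of $C_y$, so one of its accesses departs at a node of $H_{C_y}$.

If the path from the root of $C$ to $y$ has a non-preferred edge, that access also departs at a node of $\Ctop$. By Fact~\ref{fact:branch}, applied to the nodes at which each access departs, there are at most $\sum_t\ell(x_t)$ such busy visits in total.

From now on, $y$ is the exit of $\Ctop$ reached by following preferred children. Then $H_C=H_{\Ctop}\cup H_{C_y}$, where $C_y$ and $H_{C_y}$ are read as empty if $y\notin C$. List the accesses that depart at a node of $H_C$. Give each a \emph{letter}, which says whether that node is in $\Ctop$ or in $C_y$, and a \emph{side}, which says whether it departs to the left or to the right. Let $w_C$ be the string of letters, and let $w^{\mathtt L}_C$ and $w^{\mathtt R}_C$ be its restrictions to the two sides. Write $\runs(w)$ for the number of maximal runs of equal letters in $w$. Between two visits to $y$, some access departs at a node of $H_{\Ctop}$. So there are at most $\runs(w_C)$ busy visits to $y$.

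Let $c(C)$ be the number of changes of side in the list of $C$, and let $b(C):=\runs(w^{\mathtt L}_C)+\runs(w^{\mathtt R}_C)$. We claim that
\begin{equation}\label{eq:interleave}
\runs(w_C)\le3b(C)+c(C)-c(\Ctop)-c(C_y).
\end{equation}
This is trivial if the list is empty. Otherwise, cut the list into at most $b(C)$ stretches, in each of which the side determines the letter. If a stretch uses one letter, it has no changes of letter, and its changes of side reappear in exactly one of the lists of $\Ctop$ and $C_y$. If it uses both letters, its changes of letter are its changes of side, and it contains no change of side in either of these two lists. Putting the stretches together adds at most $b(C)-1$ to each of $\runs(w_C)-1$, $c(\Ctop)$ and $c(C_y)$. This proves~\eqref{eq:interleave}.

Sum~\eqref{eq:interleave} over the clusters with at least two nodes. The terms $c(\cdot)$ telescope to at most the sum of $c(C)$ over those clusters that are neither a top part nor a bottom part reached by preferred children. The segments $H_C$ of these clusters are disjoint, so this sum is at most $\sum_t\ell(x_t)$.

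It remains to bound $\sum_Cb(C)$. The segments $H_C$ form a laminar family, and hence so do their intervals (Definition~\ref{def:segments}). Let $\cT'$ be a reference tree in which each nonempty $\lambda(H_C)$ and $\rho(H_C)$ is the leaf set of a node. If $\lambda(H_{\Ctop})$ and $\lambda(H_{C_y})$ are both nonempty, they are the children of the node $\lambda(H_C)$, which switches exactly $\runs(w_C^{\mathtt L})$ times. Otherwise $\runs(w_C^{\mathtt L})\le1$. The same holds on the right. A node of $\cT'$ is used at most once in this way, because its interval meets at least two subtrees hanging off $H_C$ and $C$ is the smallest cluster containing the parents of all of them. Thus $\sum_Cb(C)\le\ALT_{\cT'}(X)+2n$, and the lemma follows.
\end{proof}

We need no definition of the Funnel bound, only the following results.

\begin{fact}[{\cite[Section~4]{LW20}}]\label{fact:lw}
Let $K=2^{2^k}$ and $n=2^K$.
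\begin{enumerate}
\item[(a)] There is a sequence $S$ over $[K]$ of length $(K/2+1)K\lg K$, in which each key occurs at most $K\lg K$ times, such that $\Funnel(S)\ge\Omega(|S|\lg\lg K)$ and $\ALT_\cT(S)\le O(|S|)$ for all reference trees $\cT$ on $[K]$.
\item[(b)] For $0\le i\le n/2$, let $V_i:=\{i+2^0,\ldots,i+2^{K-1}\}$. Let $u$ be an internal node of a reference tree on $[n]$, with $s$ leaves below it and $s'$ leaves below its smaller child. Let $\mu_i(u)$ be the minimum, over the two children of $u$, of the number of keys of $V_i$ below that child. Then $\sum_i\mu_i(u)\le O(s'\lg(s/s'))$.
\item[(c)] The Funnel bound depends only on the relative order of the keys, and it is superadditive under concatenation.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:separation}]
Let $S_i$ be $S$ with each key $j$ replaced by $i+2^{j-1}$. Let $X_i$ consist of $n$ copies of $S_i$, and let $\tilde X$ be the concatenation of $X_0,\ldots,X_{n/2}$. Its length is $m=(n/2+1)n|S|$. By Fact~\ref{fact:lw}(a) and~(c),
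\[\Funnel(\tilde X)\ge\Omega(m\lg\lg K)=\Omega(m\lg\lg\lg n).\]
The same bound holds for $\OPT(\tilde X)$, since $\Funnel(\tilde X)\le O(\OPT(\tilde X))$~\cite{Wil89}.

Consider any reference tree on $[n]$. The nodes that have keys of $V_i$ below both children induce a reference tree with $K$ leaves, and every other node switches at most once during $X_i$. The Alternation bound is subadditive under concatenation, so by Fact~\ref{fact:lw}(a) its value on $X_i$ is at most $n+O(n|S|)=O(|X_i|)$. In particular, $\ALT_\cT(\tilde X)\le O(m)$ for all $\cT$.

Now fix $\cT$ and $\cD$. Apply Lemma~\ref{lemma:path} to $X_i$, letting each node prefer a child with the most keys of $V_i$ below it. Then $\sum_{x\in V_i}\ell(x)=\sum_u\mu_i(u)$, and each key occurs $O(n|S|/K)$ times in $X_i$. The previous paragraph applies to $\cT'$ as well, so
\[\ALTT_\cD(X_i)\le O(|X_i|)+O(n|S|/K)\cdot\sum_u\mu_i(u).\]
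To sum the bound of Fact~\ref{fact:lw}(b) over $u$, give a share $\lg(s/s')$ to each leaf below the smaller child of $u$. The shares of one leaf add up to at most $\lg n=K$. Hence $\sum_i\sum_u\mu_i(u)\le O(nK)$, and $\sum_i\ALTT_\cD(X_i)\le O(m)$.

Finally, in each of the fewer than $n$ clusters that are not singletons, at most one visit straddles the boundary between $X_i$ and $X_{i+1}$. So $\ALTT_\cD(\tilde X)\le O(m)+n^2\le O(m)$.
\end{proof}

\end{document}
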